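\documentclass[reqno]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Haus}{\mathcal{H}^{2n-1}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Real}{Re}

\keywords{Pluriharmonic measure; complex Monge--Amp\`ere operator; Hausdorff dimension; Bochner identity; obstacle problem}
\subjclass[2020]{32U35, 32W20, 31A15, 28A78}

\begin{document}

\title{Hausdorff dimension of pluriharmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the conjecture of Binder and DeMarco that the pluriharmonic measure of every nonpluripolar compact set in $\CC^n$ has Hausdorff dimension at most $2n-1$. This measure is the Monge--Amp\`ere measure of the Green function with pole at infinity, and for $n=1$ the bound is the theorem of Jones and Wolff. We show that the measure is carried by a rectifiable set of $\sigma$-finite $(2n-1)$-dimensional measure. The exponent is sharp. More generally, we describe the Monge--Amp\`ere measure of a locally bounded plurisubharmonic function on the set where it coincides with a $C^2$ function. The proof combines a Bochner identity with an obstacle problem.
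\end{abstract}

\maketitle

\section{Introduction}

The size of the sets that carry harmonic measure is a classical question of potential theory, with close ties to conformal mapping and complex dynamics. For a Borel measure $\mu$ on a Euclidean space, it is measured by
\[
\dim\mu=\inf\{\dim_H S : S\text{ is a Borel set whose complement is $\mu$-null}\}.
\]
{\O}ksendal \cite{O81} conjectured that planar harmonic measure always has dimension at most one. Makarov \cite{M85} proved this for simply connected domains, and Jones and Wolff \cite{JW88} proved it in general. Later, Wolff \cite{W93} showed that a set of $\sigma$-finite length carries the measure.

In several complex variables, the role of harmonic measure is played by the following object. Let $\mathcal{L}$ be the class of plurisubharmonic (psh) functions $u$ on $\CC^n$ for which $u-\log(1+|z|)$ is bounded above. The Green function of a nonpluripolar compact set $K\subset\CC^n$ with pole at infinity is
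\begin{equation}\label{eq:Green}
G_K=\big(\sup\{u\in\mathcal{L}: u\leq 0\text{ on }K\}\big)^*,
\end{equation}
where the star denotes upper semicontinuous regularization. This function is psh and locally bounded. Hence the measure
\begin{equation}\label{eq:muK}
\mu_K=(dd^cG_K)^n
\end{equation}
is defined by the theory of Bedford and Taylor \cite{BT82}. It is called the \emph{pluriharmonic measure}, or complex equilibrium measure, of $K$. Up to normalization, it is harmonic measure with pole at infinity when $n=1$, and it is the limiting distribution of the Fekete points of $K$ in every dimension \cite{BBW11}.

For the Laplacian in $\RR^N$, $N\geq3$, the analogue of the Jones--Wolff theorem is false: Wolff \cite{W95} constructed domains whose harmonic measure has dimension larger than $N-1$. Bourgain \cite{B87} proved the upper bound $N-b_N$ for some $b_N>0$. Explicit constants were given in \cite{BG24,ABG26}, and very recently $b_N$ was shown to be bounded below independently of $N$ \cite{Gap26,Drop26}. In another direction, Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa, and Volberg \cite{AHM16} proved that harmonic measure is rectifiable on any set of finite $\mathcal{H}^{N-1}$ measure on which it is absolutely continuous with respect to $\mathcal{H}^{N-1}$.

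Binder and DeMarco \cite{BD03} proposed that the planar theorem does survive in $\CC^n$ if harmonic measure is replaced by \eqref{eq:muK}. They conjectured that
\begin{equation}\label{eq:conjecture}
\dim\mu_K\leq 2n-1
\end{equation}
for general $K$, and they proved it when $K$ is the filled Julia set of a regular polynomial endomorphism. Their proof uses Lyapunov exponents and inverse branches of the map. Dinh and Dupont \cite{DD04} obtained related bounds for meromorphic maps. Outside dynamics, $\mu_K$ can be computed for special sets, such as symmetric convex bodies in $\RR^n$ \cite{BT86}.

A related line of work concerns Monge--Amp\`ere measures on contact sets. Berman \cite{B09} computed the Monge--Amp\`ere measure of the psh envelope of a regular function $\phi$. Di Nezza and Trapani \cite{DT21} proved, on compact K\"ahler manifolds, that the Monge--Amp\`ere measures of any potential $u\leq\phi$ and of $\phi$ agree on $\{u=\phi\}$. The inequality $u\leq\phi$ excludes a singular part. The function $G_K$ satisfies the opposite inequality $G_K\geq0$, so these results do not apply to $\mu_K$.

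When $n\geq2$, we are not aware of any earlier bound for $\dim\mu_K$ smaller than $2n$ that is valid for all compact sets. Here we prove \eqref{eq:conjecture} for every nonpluripolar compact set, in the stronger form of Wolff's theorem and with a rectifiable carrier (Theorem \ref{thm:A}). This follows from a local result on contact sets, in which no inequality between $u$ and $\phi$ is assumed (Theorem \ref{thm:B}).

\subsubsection*{Idea of the proof}
Call a zero $x$ of $G_K$ flat if $G_K(y)=o(|y-x|)$ as $y\to x$. Subharmonicity alone shows that the zeros which are not flat form a set of $\sigma$-finite $\Haus$ measure. The problem is therefore to show that the flat zeros carry no mass.

In the plane, the basic tool is a lower bound for the integral of $\log|\nabla G_K|$ against harmonic measure \cite{C85,JW88}. It is applied after the domain has been modified by linear potential theory. In $\CC^n$, the gradient of a smooth maximal psh function is holomorphic along the leaves of its Monge--Amp\`ere foliation \cite{BK77}, which suggests a similar bound. However, $G_K$ need not be smooth, the foliation need not exist, and linear modifications are not available.

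Our starting point is the identity behind the recent work of Dong and Kwon \cite[Section 4]{DK26} on the Muskat problem with surface tension. In the periodic case it is due to Alazard and Bresch \cite{AB24}. Let $Q$ be the pressure, a positive harmonic function vanishing on the interface. They use the divergence theorem to write a boundary integral of no evident sign as the bulk integral of
\begin{equation}\label{eq:DK}
\Delta|\nabla Q|=\frac{|\nabla Q|^2|\nabla^2Q|^2-|\nabla^2Q\,\nabla Q|^2}{|\nabla Q|^3}.
\end{equation}
The numerator is the defect in the Cauchy--Schwarz inequality. The resulting sign does not depend on the smoothness of the interface, so it survives approximation. We carry out this scheme for the linearized Monge--Amp\`ere operator of a function $|z|^2+v$ with $v\geq0$. In place of $|\nabla Q|$ we use
\[
\log W,\qquad W=|\partial v|^2+v+\eta,\qquad \eta>0.
\]
The holomorphic second derivatives of $v$ produce the same defect as in \eqref{eq:DK}. After integration against $v$, the only term that is neither signed nor bounded is $v\Delta v/W$, integrated against the Monge--Amp\`ere measure (Theorem \ref{thm:Bochner}). The pointwise computation is related to the gradient estimate of B{\l}ocki \cite{Bl09}.

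We cannot control this term for the given function, so we replace that function by a larger one. Let $E$ be a compact set of flat zeros. We solve an obstacle problem whose upper obstacle $\psi$ is a function of the distance to $E$, using the approximation of Berman \cite{B19}. The solution has at least as much mass on $E$ as the given function, and all of its mass lies on the contact set. Since the distance function is semiconcave and solves the eikonal equation, we can arrange that $\psi\Delta\psi\lesssim|\nabla\psi|^2$. The troublesome term is then bounded, while $W=\eta$ on $E$. Letting $\eta\to0$, we bound the mass of $E$ by a mixed Monge--Amp\`ere mass of lower degree (Theorem \ref{thm:obstacle}). Slicing and induction on $n$ finish the argument. The planar theorems of \cite{JW88,W93} are not used.

Finally, rectifiability follows from the Riesz transform argument of \cite{AHM16}. This step is not needed for \eqref{eq:conjecture} or for $\sigma$-finiteness.

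\subsubsection*{Organization of the paper}
Section \ref{sec:main} fixes the notation and states the two main theorems. Section \ref{sec:prelim} collects the known results that we use. We prove the Bochner identity in Section \ref{sec:Bochner} and apply it to the obstacle problem in Section \ref{sec:obstacle}. Section \ref{sec:proofs} contains the proofs of the main theorems. The obstacles are constructed in Appendix \ref{app:obstacles}.

\section{Notation and Main results}\label{sec:main}

\subsection{Notation}
We write $B_r(x)$ for the open ball with center $x$ and radius $r$, and $B_r=B_r(0)$. The subscripts $i,j,p$ and their conjugates denote complex derivatives, so that $v_{i\bar j}=\partial^2v/\partial z_i\partial\bar z_j$. For a real function $v$, we set
\[
|\partial v|^2=\sum_p|v_p|^2=\tfrac14|\nabla v|^2,\qquad \Box v=\sum_p v_{p\bar p}=\tfrac14\Delta v.
\]
We use the normalization $dd^c=\sqrt{-1}\,\partial\bar\partial$ and put $\beta=dd^c|z|^2$. Thus $\beta^n$ is a multiple of Lebesgue measure. A function $w$ is \emph{$\beta$-psh} if $w+|z|^2$ is psh, and then we write $\omega_w=\beta+dd^cw$. These notions make sense on a flat torus $\TT=\CC^n/\Lambda$, where $\Lambda$ is a lattice. We put $V=\int_\TT\beta^n$.

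A measure is \emph{carried} by a Borel set if the complement of that set is null. A subset of $\CC^n$ is \emph{rectifiable} if it is covered by an $\Haus$-null set and countably many Lipschitz images of $\RR^{2n-1}$. Such a set has $\sigma$-finite $\Haus$ measure. We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on $n$.

For a locally bounded upper semicontinuous function $w$ on an open set $U$, the set of \emph{flat zeros} of $w$ is
\[
F(w)=\Big\{x\in U: w(x)=0\ \text{ and }\ \sup_{B_r(x)}w=o(r)\text{ as }r\to0\Big\}.
\]
This is a Borel set, since $\sup_{B_r(x)}w$ is lower semicontinuous in $x$ and it suffices to test dyadic radii.

\subsection{Main results}
We begin with the solution of the conjecture \eqref{eq:conjecture}.

\begin{theorem}\label{thm:A}
Let $n\geq1$ and let $K\subset\CC^n$ be a nonpluripolar compact set. Then
\[
\limsup_{r\to0}\frac1r\sup_{B_r(x)}G_K>0\quad\text{for $\mu_K$-almost every }x,
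\]
and $\mu_K$ is carried by a rectifiable Borel set. In particular, $\mu_K$ is carried by a set of $\sigma$-finite $\Haus$ measure, and $\dim\mu_K\leq2n-1$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The exponent is sharp. If $K$ is a closed ball, then $\mu_K$ is a multiple of surface measure on $\partial K$.
\item No regularity of $K$ or continuity of $G_K$ is assumed. Hausdorff dimension cannot be replaced by packing dimension, already for $n=1$; see \cite{GM26}.
\item The theorem applies, for instance, to the bifurcation measure of polynomials of a given degree, which is the pluriharmonic measure of the connectedness locus \cite{DF08}.
\end{enumerate}
\end{remark}

Theorem \ref{thm:A} is the case $\phi=0$ of the following local statement.

\begin{theorem}\label{thm:B}
Let $u$ be a locally bounded psh function on an open set $U\subset\CC^n$, and let $\phi\in C^2(U)$. Set $Z=\{u=\phi\}$ and $F=F(u-\phi)$. Then
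\begin{equation}\label{eq:flat-formula}
\one_F\,(dd^cu)^n=\one_F\,(dd^c\phi)^n,
\end{equation}
and $Z\setminus F$ is rectifiable. Consequently,
\begin{equation}\label{eq:decomposition}
\one_Z\,(dd^cu)^n=\one_Z\,(dd^c\phi)^n+\sigma,
\end{equation}
where $\sigma$ is a nonnegative measure carried by a rectifiable Borel set.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item If $u\leq\phi$, then $F=Z$ and $\sigma=0$, in agreement with \cite{B09,DT21}.
\item Replacing the constraint in \eqref{eq:Green} by $u\leq\phi$ on $K$ gives the weighted Green function. Its Monge--Amp\`ere measure is carried by the set where it equals $\phi$; see \cite[Appendix B]{ST97}. Hence \eqref{eq:decomposition} is the Lebesgue decomposition of the weighted equilibrium measure for every $C^2$ weight. In particular, the singular part has dimension at most $2n-1$.
\end{enumerate}
\end{remark}

\section{Preliminaries}\label{sec:prelim}
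We recall the properties of the Monge--Amp\`ere operator that are used below, followed by some results from geometric measure theory.

\subsection{Complex Monge--Amp\`ere operator}
For locally bounded psh functions $u^1,\dots,u^n$, the product $dd^cu^1\wedge\dots\wedge dd^cu^n$ is a nonnegative Radon measure, symmetric and additive in each argument. The next proposition is taken from \cite{BT82,BT87}; see also \cite{GZ17}.

\begin{proposition}\label{prop:BT}
All psh functions in this statement are locally bounded.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The products converge weakly when their arguments converge locally uniformly or decrease to locally bounded limits. Their masses on a compact set are bounded in terms of the sup norms of the arguments on a neighborhood of that set.
\item If $u\leq v$, then $\one_{\{u=v\}}(dd^cu)^n\leq\one_{\{u=v\}}(dd^cv)^n$.
\item If $K$ is compact and nonpluripolar, then $\mu_K$ is carried by $\{G_K=0\}$.
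\end{enumerate}
\end{proposition}

Part (ii) is a case of the standard inequality $(dd^c\max\{u,v\})^n\geq\one_{\{u\geq v\}}(dd^cu)^n$. Parts (i) and (ii) are local, so they also hold for $\beta$-psh functions on $\TT$.

\begin{proposition}\label{prop:slicing}
Let $n\geq2$, let $u$ be a continuous psh function on $\CC^n$, and let $E$ be compact. Write $E_t=\{z'\in\CC^{n-1}:(z',t)\in E\}$. Then
\[
\int_E(dd^cu)^{n-1}\wedge dd^c|z_n|^2=\int_\CC\left(\int_{E_t}\big(dd^cu(\cdot,t)\big)^{n-1}\right)dd^c|t|^2.
\]
\end{proposition}
\begin{proof}
First replace $\one_E$ by a continuous function with compact support. For smooth $u$, the formula is then Fubini's theorem. It extends to continuous $u$ by mollification, Proposition \ref{prop:BT} (i), and dominated convergence in $t$. Finally, let the test functions decrease to $\one_E$.
\end{proof}

We also use the theorem of Aubin \cite{A78} and Yau \cite{Y78}, on a flat torus.

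\begin{proposition}\label{prop:AY}
For $k>0$ and $h\in C^\infty(\TT)$, there exists $v\in C^\infty(\TT)$ with $\omega_v>0$ and $\omega_v^n=e^{kv+h}\beta^n$.
\end{proposition}

\subsection{Densities and Riesz transforms}
For a finite Borel measure $\nu$ with compact support in $\CC^n=\RR^{2n}$, we put
\[
\Theta_\nu(x)=\limsup_{r\to0}\frac{\nu(B_r(x))}{r^{2n-1}},\qquad
R_r\nu(x)=\int_{|x-y|>r}\frac{x-y}{|x-y|^{2n}}\,d\nu(y).
\]
The following comparison is \cite[Theorem 6.9]{M95}.

\begin{proposition}\label{prop:density}
Let $S$ be a Borel set and $0<\lambda<\infty$. If $\Theta_\nu\geq\lambda$ on $S$, then $\lambda\Haus(S)\lesssim\nu(S)$. If $\Theta_\nu\leq\lambda$ on $S$, then $\nu(S)\lesssim\lambda\Haus(S)$.
\end{proposition}

The next result is needed only for rectifiability. Part (i) is due to Nazarov, Treil, and Volberg; see \cite{V03}, and \cite{AHM16} for this formulation. Part (ii) is due to Nazarov, Tolsa, and Volberg \cite{NTV14}, and to David and L\'eger \cite{L99} in the plane.

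\begin{proposition}\label{prop:Riesz}
Let $S$ be a Borel set.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Suppose that $\nu(S)>0$, and that $\Theta_\nu(x)<\infty$ and $\sup_{r>0}|R_r\nu(x)|<\infty$ for all $x\in S$. Then there is a Borel set $S_0\subset S$ with $\nu(S_0)>0$ such that the Riesz transform is bounded on $L^2(\nu|_{S_0})$.
\item If $\Haus(S)<\infty$ and the Riesz transform is bounded on $L^2(\Haus|_S)$, then $S$ is rectifiable.
\end{enumerate}
\end{proposition}

To identify the density in \eqref{eq:flat-formula} when $\phi\neq0$, we use a theorem of Ambrosio, Ponce, and Rodiac \cite{APR20}.

\begin{proposition}\label{prop:APR}
Let $w$ be locally integrable on an open subset of $\RR^N$, and suppose that $\Delta w$ is a locally finite signed measure. Then the density of the absolutely continuous part of $\Delta w$ vanishes almost everywhere on $\{w=0\}$.
\end{proposition}

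\section{Bochner identity for the complex Monge--Amp\`ere operator}\label{sec:Bochner}

This section contains the counterpart of \eqref{eq:DK}. Let $v\in C^\infty(\TT)$ satisfy $\omega_v>0$. We write
\[
g_{i\bar j}=\delta_{ij}+v_{i\bar j},\qquad f=\det(g_{i\bar j}),\qquad L=\sum_{i,j}g^{i\bar j}\partial_i\partial_{\bar j},\qquad |\xi|_g^2=\sum_{i,j}g^{i\bar j}\xi_i\overline{\xi_j},
\]
where $(g^{i\bar j})$ is the inverse metric. Then $\omega_v^n=f\beta^n$ and $(L\zeta)\,\omega_v^n=n\,dd^c\zeta\wedge\omega_v^{n-1}$. By Stokes' theorem, $L$ is symmetric with respect to $\omega_v^n$, and
\begin{equation}\label{eq:masses}
\int_\TT\omega_v^n=\int_\TT\beta\wedge\omega_v^{n-1}=V.
\end{equation}

\begin{theorem}\label{thm:Bochner}
Suppose in addition that $v\geq0$. Let $\eta>0$ and $W=|\partial v|^2+v+\eta$. Then for every $M>0$,
\begin{equation}\label{eq:entropy}
\int_\TT\log\frac MW\;\omega_v^n\leq\int_\TT\log\frac M{v+\eta}\;\beta\wedge\omega_v^{n-1}+\frac1n\int_\TT\left(2+\frac{v\,\Box v}{W}\right)\omega_v^n.
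\end{equation}
\end{theorem}

The inequality contains no derivative of $f$ and no ellipticity constant. This will allow us to pass to degenerate limits.

\subsection{Pointwise identity}
\begin{lemma}\label{lem:pointwise}
Under the assumptions of Theorem \ref{thm:Bochner}, we have
\begin{equation}\label{eq:pointwise}
L\log W=\mathcal{K}+\frac{\Box v}{W}+\frac2f\Real\sum_pv_{\bar p}\left(\frac fW\right)_p,
\end{equation}
where
\[
\mathcal{K}=\frac1{W^2}\left(W\sum_p|\partial v_p|_g^2-\Big|\sum_pv_{\bar p}\,\partial v_p\Big|_g^2+\sum_{i,j}g_{i\bar j}v_{\bar i}v_j\right)\geq0.
\]
\end{lemma}
\begin{proof}
Since $W\geq\sum_p|v_p|^2$, the sign of $\mathcal{K}$ follows from the Cauchy--Schwarz inequality.

Every term of \eqref{eq:pointwise} is invariant under unitary changes of coordinates. We may therefore assume that $g_{i\bar j}=\lambda_i\delta_{ij}$ at the point considered, so that $v_{i\bar j}=(\lambda_i-1)\delta_{ij}$ there. Put $A_i=\sum_pv_{\bar p}v_{pi}$. At this point,
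\begin{equation}\label{eq:first-derivative}
W_i=A_i+(\lambda_i-1)v_i+v_i=A_i+\lambda_iv_i
\end{equation}
and
\[
W_{i\bar i}=\sum_p|v_{pi}|^2+(\lambda_i-1)^2+(\lambda_i-1)+2\Real\sum_pv_{\bar p}v_{i\bar ip}.
\]
We divide by $\lambda_i$ and sum over $i$. Since $(\lambda_i-1)^2+(\lambda_i-1)=\lambda_i(\lambda_i-1)$ and $f_p/f=\sum_iv_{i\bar ip}/\lambda_i$, this gives
\begin{equation}\label{eq:LW}
LW=\sum_p|\partial v_p|_g^2+\Box v+\frac2f\Real\sum_pv_{\bar p}f_p.
\end{equation}
By \eqref{eq:first-derivative}, we also have $|A_i|^2=|W_i|^2-2\lambda_i\Real(v_{\bar i}W_i)+\lambda_i^2|v_i|^2$. Hence
\begin{equation}\label{eq:gradW}
|\partial W|_g^2=\sum_i\frac{|A_i|^2}{\lambda_i}+2\Real\sum_pv_{\bar p}W_p-\sum_i\lambda_i|v_i|^2.
\end{equation}
Substituting \eqref{eq:LW} and \eqref{eq:gradW} into $L\log W=W^{-1}LW-W^{-2}|\partial W|_g^2$, we obtain \eqref{eq:pointwise}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Bochner}}
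We integrate \eqref{eq:pointwise} against $v\,\omega_v^n=vf\beta^n$. By the symmetry of $L$, the left-hand side becomes
\[
\int_\TT(\log W)(Lv)\,\omega_v^n=n\int_\TT\log W\,\big(\omega_v^n-\beta\wedge\omega_v^{n-1}\big).
\]
For the last term, integration by parts gives
\[
2\Real\sum_p\int_\TT v\,v_{\bar p}\left(\frac fW\right)_p\beta^n=-2\int_\TT\frac{|\partial v|^2+v\,\Box v}{W}\,\omega_v^n.
\]
Therefore,
\begin{equation}\label{eq:integral-identity}
n\int_\TT\log W\,\big(\omega_v^n-\beta\wedge\omega_v^{n-1}\big)+\int_\TT\frac{2|\partial v|^2+v\,\Box v}{W}\,\omega_v^n=\int_\TT v\,\mathcal{K}\,\omega_v^n\geq0.
\end{equation}
By \eqref{eq:masses}, we may replace $\log W$ by $\log(W/M)$ in \eqref{eq:integral-identity}. Since $|\partial v|^2\leq W$ and $v+\eta\leq W$, we obtain \eqref{eq:entropy}. \hfill\qed

\section{Estimates for the obstacle problem}\label{sec:obstacle}

We now apply Theorem \ref{thm:Bochner} to a suitable majorant of a given function. In this section, $E\subset\TT$ is a nonempty compact set and $d$ denotes the distance to $E$ in $\TT$.

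\begin{theorem}\label{thm:obstacle}
Let $w\geq0$ be a bounded $\beta$-psh function on $\TT$ such that
\begin{equation}\label{eq:uniformly-flat}
\sup_{\{d\leq r\}}w=o(r)\quad\text{as }r\to0.
\end{equation}
Then there is a Lipschitz $\beta$-psh function $v\geq w$ on $\TT$ which also satisfies \eqref{eq:uniformly-flat}, and for which
\begin{equation}\label{eq:degree-reduction}
\int_E\omega_v^n\leq\int_{\{v=0\}}\beta\wedge\omega_v^{n-1}.
\end{equation}
\end{theorem}

We first treat smooth obstacles and then pass to an obstacle that vanishes on $E$.

\subsection{Smooth obstacles}
\begin{proposition}\label{prop:smooth-obstacle}
Let $\psi\in C^\infty(\TT)$, and let $w$ be $\beta$-psh with $0\leq w\leq\psi$. Then there is a $\beta$-psh function $v\in C^1(\TT)$ with
\[
w\leq v\leq\psi,\qquad\|\nabla v\|_{L^\infty}\leq\|\nabla\psi\|_{L^\infty},
\]
which has the following property. Suppose that $\eta>0$ and
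\begin{equation}\label{eq:obstacle-condition}
\psi\,\Box\psi\leq4n\big(|\partial\psi|^2+\eta\big)\quad\text{on }\TT.
\end{equation}
Then for every $M>0$,
\begin{equation}\label{eq:smooth-obstacle}
\int_\TT\log\frac M{|\partial\psi|^2+\psi+\eta}\;\omega_v^n\leq\int_\TT\log\frac M{v+\eta}\;\beta\wedge\omega_v^{n-1}+6V.
\end{equation}
\end{proposition}
\begin{proof}
We use the approximation of \cite{B19}. For each integer $k\geq2$, Proposition \ref{prop:AY} gives a smooth function $v^{(k)}$ such that
\begin{equation}\label{eq:penalized}
\omega_k:=\beta+dd^cv^{(k)}>0,\qquad\omega_k^n=f^{(k)}\beta^n,\qquad f^{(k)}=k^{-n}e^{k(v^{(k)}-\psi)}.
\end{equation}

\noindent\emph{Step 1. A priori estimates.} Let $L$ be the operator of Section \ref{sec:Bochner} associated with $v^{(k)}$, and let $e\in\RR^{2n}$ be a unit vector. We differentiate the logarithm of the equation in \eqref{eq:penalized} once and twice. By the concavity of $\log\det$,
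\[
L\partial_ev^{(k)}=k\,\partial_e(v^{(k)}-\psi),\qquad L\Box v^{(k)}\geq k\,\Box(v^{(k)}-\psi).
\]
Evaluating at maximum points of $\partial_ev^{(k)}$ and $\Box v^{(k)}$, and using $\omega_k>0$, we find
\begin{equation}\label{eq:a-priori}
|\nabla v^{(k)}|\leq\|\nabla\psi\|_{L^\infty},\qquad-n<\Box v^{(k)}\leq\max_\TT\Box\psi.
\end{equation}
The arithmetic-geometric mean inequality now gives $f^{(k)}\leq C_\psi$, with $C_\psi$ independent of $k$. By \eqref{eq:penalized}, it follows that
\begin{equation}\label{eq:upper}
v^{(k)}\leq\psi+k^{-1}\log(k^nC_\psi).
\end{equation}

For the lower bound, put $\theta=1-1/k$. Let $x$ be a maximum point of the upper semicontinuous function $\theta w-v^{(k)}$. Up to an additive constant, the smooth function $v^{(k)}+\theta|z|^2$ touches the psh function $\theta(w+|z|^2)$ from above at $x$. Its complex Hessian at $x$ is therefore nonnegative, that is, $\omega_k\geq\beta/k$ at $x$. Hence $f^{(k)}(x)\geq k^{-n}$, and so $v^{(k)}(x)\geq\psi(x)\geq\theta w(x)$. By the choice of $x$,
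\begin{equation}\label{eq:lower}
v^{(k)}\geq(1-1/k)\,w\geq0\quad\text{on }\TT.
\end{equation}

\noindent\emph{Step 2. Convergence.} By \eqref{eq:a-priori}--\eqref{eq:lower}, the functions $v^{(k)}$ and their Laplacians are uniformly bounded. Thus $(v^{(k)})$ is bounded in $W^{2,q}(\TT)$ for every $q<\infty$. After passing to a subsequence, it converges in $C^1(\TT)$ to a $\beta$-psh function $v$. This function satisfies the stated bounds and does not depend on $\eta$.

On $\{v=\psi\}$ we have $\nabla v=\nabla\psi$, because $\psi-v\geq0$ is $C^1$. On $\{v<\psi\}$ we have $f^{(k)}\to0$ pointwise. Since $f^{(k)}\leq C_\psi$, dominated convergence shows that
\begin{equation}\label{eq:contact-principle}
\int_\TT a^{(k)}\,\omega_k^n\to0
\end{equation}
whenever the functions $a^{(k)}$ are uniformly bounded and tend to zero pointwise on $\{v=\psi\}$.

\medskip
\noindent\emph{Step 3. Passage to the limit.} Set
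\[
W^{(k)}=|\partial v^{(k)}|^2+v^{(k)}+\eta,\qquad \widetilde W=|\partial\psi|^2+\psi+\eta,\qquad\chi=\psi/\widetilde W.
\]
By \eqref{eq:lower}, we may apply \eqref{eq:entropy} to $v^{(k)}$. By \eqref{eq:contact-principle}, replacing $W^{(k)}$ with $\widetilde W$ changes its left-hand side by $o(1)$. Proposition \ref{prop:BT} (i) then shows that the first two integrals in \eqref{eq:entropy} converge to the two integrals in \eqref{eq:smooth-obstacle}.

For the remaining integral, \eqref{eq:a-priori} and \eqref{eq:contact-principle} give
\[
\int_\TT\frac{v^{(k)}\Box v^{(k)}}{W^{(k)}}\,\omega_k^n=\int_\TT\chi\,\Box\psi\;\omega_k^n+\int_\TT\chi\,\Box(v^{(k)}-\psi)\,\omega_k^n+o(1).
\]
The first term on the right is at most $4nV$ by \eqref{eq:obstacle-condition}. To estimate the second, note that \eqref{eq:penalized} implies
\[
f^{(k)}\,\Box(v^{(k)}-\psi)=\frac1kf^{(k)}\,\Box\log f^{(k)}\leq\frac1k\Box f^{(k)}.
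\]
Since $\chi$ is smooth and nonnegative, we obtain
\[
\int_\TT\chi\,\Box(v^{(k)}-\psi)\,\omega_k^n\leq\frac1k\int_\TT f^{(k)}\,\Box\chi\;\beta^n\to0.
\]
Hence the upper limit of the last term in \eqref{eq:entropy} is at most $(2+4n)V/n\leq6V$. This proves \eqref{eq:smooth-obstacle}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstacle}}
The obstacles are provided by the next lemma, whose proof is in Appendix \ref{app:obstacles}.

\begin{lemma}\label{lem:obstacles}
Let $w\geq0$ be a bounded function on $\TT$ satisfying \eqref{eq:uniformly-flat}. There exist a bounded, continuous, nondecreasing function $m:[0,\infty)\to[0,\infty)$ with $m(0)=0$, and functions $D_\varepsilon\in C^\infty(\TT)$, $0<\varepsilon<1$, such that $d^2<D_\varepsilon\leq d^2+\varepsilon$ and the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The function $\psi_\varepsilon=\sqrt{D_\varepsilon}\,m(D_\varepsilon)$ is smooth, and $w\leq\psi_\varepsilon$.
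\item We have $|\partial\psi_\varepsilon|\leq m(D_\varepsilon)$.
\item For each $\eta>0$, the function $\psi_\varepsilon$ satisfies \eqref{eq:obstacle-condition} for all sufficiently small $\varepsilon$.
\end{enumerate}
\end{lemma}

Let $v_\varepsilon$ be given by Proposition \ref{prop:smooth-obstacle} with $\psi=\psi_\varepsilon$. As $\varepsilon\to0$, the obstacles converge uniformly to $\psi_0=d\,m(d^2)$. By Lemma \ref{lem:obstacles} (ii), the functions $v_\varepsilon$ are uniformly Lipschitz. Along a sequence $\varepsilon\to0$, they therefore converge uniformly to a Lipschitz $\beta$-psh function $v$ with $w\leq v\leq\psi_0$. In particular, $v$ satisfies \eqref{eq:uniformly-flat}.

Put $M=1+\max_\TT\big(m(d^2)^2+\psi_0\big)$ and fix $0<\eta<1$. For small $\varepsilon$, Lemma \ref{lem:obstacles} and \eqref{eq:smooth-obstacle} give
\[
\int_\TT\log\frac M{m(D_\varepsilon)^2+\psi_\varepsilon+\eta}\;\omega_{v_\varepsilon}^n\leq\int_\TT\log\frac M{v_\varepsilon+\eta}\;\beta\wedge\omega_{v_\varepsilon}^{n-1}+6V.
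\]
Both integrands converge uniformly, so we may pass to the limit by Proposition \ref{prop:BT} (i). The limiting integrand on the left is nonnegative on $\TT$ and equals $\log(M/\eta)$ on $E$. Consequently,
\[
\int_E\omega_v^n\leq\int_\TT\frac{\log\big(M/(v+\eta)\big)}{\log(M/\eta)}\;\beta\wedge\omega_v^{n-1}+\frac{6V}{\log(M/\eta)}.
\]
The function $v$ does not depend on $\eta$. The quotient under the integral lies in $[0,1]$ and tends to $\one_{\{v=0\}}$ as $\eta\to0$. Thus \eqref{eq:degree-reduction} follows by dominated convergence. \hfill\qed

\section{Dimension of pluriharmonic measure}\label{sec:proofs}

We estimate the mass of the flat zeros and then the size of the remaining zeros. Theorems \ref{thm:A} and \ref{thm:B} follow from these two estimates.

\subsection{Flat zeros}
\begin{proposition}\label{prop:flat}
Let $w$ be a locally bounded $\beta$-psh function on an open subset of $\CC^n$. Then
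\[
\one_{F(w)}\,\omega_w^n\leq\beta^n.
\]
\end{proposition}
\begin{proof}
We argue by induction on $n$. If $n\geq2$, we assume the statement in dimension $n-1$. If $n=1$, we assume nothing.

\medskip
\noindent\emph{Step 1. Reduction to a torus.} The statement is local and is invariant under the rescaling $w\mapsto r^{-2}w(x_0+r\,\cdot)$. We may therefore suppose that $w$ is bounded on $B_3$, and prove the inequality on $B_1$. The functions $2^\ell\sup_{B_{2^{-\ell}}(x)}w$ tend to zero on $F(w)$ as $\ell\to\infty$. By Egorov's theorem and inner regularity, applied to the measure $\omega_w^n$, it suffices to show that
\begin{equation}\label{eq:goal}
\int_E\omega_w^n\leq\int_E\beta^n
\end{equation}
for each nonempty compact set $E\subset F(w)\cap B_1$ on which this convergence is uniform.

Choose $A>0$ with $A\log2-9>\sup_{B_3}w$, and define
\[
\tilde w=
\begin{cases}
\max\{w,\,0,\,A\log|z|-|z|^2\}&\text{in }B_3,\\
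\max\{0,\,A\log|z|-|z|^2\}&\text{in }\CC^n\setminus\overline{B_2}.
\end{cases}
\]
The two formulas agree on the overlap. Hence $\tilde w$ is a bounded, nonnegative $\beta$-psh function on $\CC^n$. It equals $\max\{w,0\}$ in $B_1$, and it vanishes outside some ball $B_R$ with $R\geq3$. We regard it as a $\beta$-psh function on $\TT=\CC^n/4R\,\mathbb{Z}^{2n}$. By the choice of $E$, it satisfies \eqref{eq:uniformly-flat}. Since $w\leq\tilde w$ in $B_1$ with equality on $E$, Proposition \ref{prop:BT} (ii) gives
\begin{equation}\label{eq:chain-1}
\int_E\omega_w^n\leq\int_E\omega_{\tilde w}^n.
\end{equation}

\noindent\emph{Step 2. Reduction of the degree.} Choose a smooth function $\gamma\geq0$ on $\TT$ whose zero set is exactly $E$. After multiplying it by a small constant, we may assume that it is $\beta$-psh. Note that $\gamma=O(d^2)$. For $0<\theta<1$, the function $w'=\theta\tilde w+(1-\theta)\gamma$ is $\beta$-psh, satisfies \eqref{eq:uniformly-flat}, and is positive outside $E$. Moreover, $\omega_{w'}=\theta\omega_{\tilde w}+(1-\theta)\omega_\gamma$, so that $\omega_{w'}^n\geq\theta^n\omega_{\tilde w}^n$.

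Let $v\geq w'$ be given by Theorem \ref{thm:obstacle}. Then $\{v=0\}=E$. By Proposition \ref{prop:BT} (ii) and \eqref{eq:degree-reduction},
\begin{equation}\label{eq:chain-2}
\theta^n\int_E\omega_{\tilde w}^n\leq\int_E\omega_{w'}^n\leq\int_E\omega_v^n\leq\int_E\beta\wedge\omega_v^{n-1}.
\end{equation}

\noindent\emph{Step 3. Slicing.} We claim that
\begin{equation}\label{eq:chain-3}
\int_E\beta\wedge\omega_v^{n-1}\leq\int_E\beta^n.
\end{equation}
For $n=1$, the two sides are the same. Let $n\geq2$. We view $v$ as a periodic function on $\CC^n$ and $E$ as a subset of $B_1$. For each $t\in\CC$, the function $v(\cdot,t)$ is $\beta$-psh on $\CC^{n-1}$. Since $v$ satisfies \eqref{eq:uniformly-flat}, we have $E_t\subset F(v(\cdot,t))$. The induction hypothesis and Proposition \ref{prop:slicing}, applied to $v+|z|^2$, give
\[
\int_E\omega_v^{n-1}\wedge dd^c|z_n|^2\leq\int_E\beta^{n-1}\wedge dd^c|z_n|^2.
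\]
The same holds with any other coordinate in place of $z_n$. Summing these $n$ inequalities, we get \eqref{eq:chain-3}.

Combining \eqref{eq:chain-1}--\eqref{eq:chain-3} and letting $\theta\to1$, we obtain \eqref{eq:goal}.
\end{proof}

\subsection{Nonflat zeros}
The next proposition uses only subharmonicity. The second step of its proof follows the argument given for harmonic measure in \cite{AHM16}.

\begin{proposition}\label{prop:nonflat}
In the setting of Theorem \ref{thm:B}, the set $Z\setminus F$ has $\sigma$-finite $\Haus$ measure and is rectifiable.
\end{proposition}
\begin{proof}
It suffices to consider $(Z\setminus F)\cap B$, where $B\Subset B'\Subset U$ are balls. Choose $A>0$ so that $A|z|^2-\phi$ is psh near $\overline{B'}$. Then
\[
h=\max\{u-\phi,0\}+A|z|^2
\]
is subharmonic near $\overline{B'}$. Let $\nu$ be the restriction of $\Delta h$ to $B'$.

\medskip
\noindent\emph{Step 1. $\sigma$-finiteness.} For $x\in Z\cap B$, put $h^x(y)=\max\{u(y)-\phi(y),0\}+A|y-x|^2$. This function is nonnegative, vanishes at $x$, and differs from $h$ by an affine function. By the Poisson formula, its supremum over $B_r(x)$ is at most a constant times its mean over $\partial B_{2r}(x)$. Jensen's formula for this mean gives, for small $r$,
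\begin{equation}\label{eq:Jensen}
\sup_{B_r(x)}h^x\lesssim\int_0^{2r}\frac{\nu(B_t(x))}{t^{2n-1}}\,dt.
\end{equation}
Thus $\Theta_\nu(x)=0$ implies $x\in F$. In other words, $\Theta_\nu>0$ on $(Z\setminus F)\cap B$. By Proposition \ref{prop:density}, each set $\{\Theta_\nu\geq1/\ell\}$, $\ell\in\mathbb{N}$, has finite $\Haus$ measure. This proves the first assertion.

\medskip
\noindent\emph{Step 2. Rectifiability.} By Proposition \ref{prop:density}, the set $\{\Theta_\nu=\infty\}$ is $\Haus$-null. It remains to show that
\[
S_\ell=\{x\in Z\cap B:1/\ell\leq\Theta_\nu(x)\leq\ell\}
\]
is rectifiable for every $\ell$. By the same proposition, the restrictions of $\nu$ and $\Haus$ to $S_\ell$ are comparable.

Let $\rho_r$ be a smooth radial mollifier supported in $B_r$, obtained by scaling a fixed one, and let $\Gamma$ be the fundamental solution of $\Delta$ in $\RR^{2n}$. Fix $x\in S_\ell$. By \eqref{eq:Jensen}, we have $\sup_{B_r(x)}h^x=O(r)$, so $\nabla(h*\rho_r)(x)$ stays bounded as $r\to0$. Since $h-\Gamma*\nu$ is harmonic in $B'$, the same is true of $(\nabla\Gamma*\rho_r*\nu)(x)$. The kernel $\nabla\Gamma*\rho_r(y)$ equals $c_ny/|y|^{2n}$ for $|y|>r$, and it is $O(r^{1-2n})$ for $|y|\leq r$. Since $\Theta_\nu(x)<\infty$ and $\nu$ is finite, we conclude that $\sup_{r>0}|R_r\nu(x)|<\infty$.

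Suppose that $S_\ell$ is not rectifiable. Then it contains a Borel set $S$ with $\Haus(S)>0$ which has no rectifiable subset of positive measure; see \cite[Chapter 15]{M95}. By Proposition \ref{prop:Riesz} (i), the Riesz transform is bounded on $L^2(\nu|_{S_0})$ for some $S_0\subset S$ of positive measure. By comparability, it is bounded on $L^2(\Haus|_{S_0})$. Proposition \ref{prop:Riesz} (ii) then shows that $S_0$ is rectifiable, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
By Proposition \ref{prop:nonflat}, the set $Z\setminus F$ is rectifiable, and in particular Lebesgue null. Hence \eqref{eq:decomposition} follows from \eqref{eq:flat-formula}, with $\sigma=\one_{Z\setminus F}(dd^cu)^n$. We prove \eqref{eq:flat-formula} in two steps.

\medskip
\noindent\emph{Step 1. Upper bound.} Let $B\subset U$ be a ball, and let $\alpha$ be a positive definite $(1,1)$-form with constant coefficients such that $\alpha\geq dd^c\phi$ on $B$. With $w=u-\phi$, we have $\alpha+dd^cw=dd^cu+(\alpha-dd^c\phi)$. Hence $(dd^cu)^n\leq(\alpha+dd^cw)^n$ on $B$. A complex linear change of variables transforms $\alpha$ into $\beta$ and preserves flat zeros. Proposition \ref{prop:flat} therefore gives
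\begin{equation}\label{eq:alpha}
\one_F\,(dd^cu)^n\leq\alpha^n\quad\text{on }B.
\end{equation}
In particular, $\one_F(dd^cu)^n=\kappa\,\beta^n$ for a locally bounded function $\kappa\geq0$. Let $x$ be a Lebesgue point of $\kappa$ at which $dd^c\phi(x)\geq0$. We apply \eqref{eq:alpha} with $\alpha=dd^c\phi(x)+t\beta$ on a small ball centered at $x$, and let $t\downarrow0$. This yields
\begin{equation}\label{eq:density-upper}
\kappa(x)\leq\det\big(\phi_{i\bar j}(x)\big).
\end{equation}
If $\phi=0$, then $\kappa=0$ almost everywhere, and \eqref{eq:flat-formula} is already proved.

\medskip
\noindent\emph{Step 2. Lower bound.} Let $H\geq0$ be the Hermitian matrix formed by the densities of the absolutely continuous parts of the measures $u_{i\bar j}$. For a constant positive definite Hermitian matrix $(a^{i\bar j})$, the operator $\sum a^{i\bar j}\partial_i\partial_{\bar j}$ is the Laplacian in suitable linear coordinates. Proposition \ref{prop:APR}, applied to $u-\phi$, gives $\sum a^{i\bar j}(H_{i\bar j}-\phi_{i\bar j})=0$ almost everywhere on $Z$. Finitely many such matrices span the Hermitian matrices, so $H=(\phi_{i\bar j})$ almost everywhere on $Z$. In particular, $dd^c\phi\geq0$ and \eqref{eq:density-upper} hold almost everywhere on $F$.

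The mollifications $u*\rho_r$ decrease to $u$ as $r\downarrow0$, and their complex Hessians converge to $H$ almost everywhere. By Fatou's lemma and Proposition \ref{prop:BT} (i), we have $(dd^cu)^n\geq(\det H)\,\beta^n$. Hence $\kappa\geq\det(\phi_{i\bar j})$ almost everywhere on $F$. Together with \eqref{eq:density-upper}, this proves \eqref{eq:flat-formula}. \hfill\qed

\subsection{Proof of Theorem \ref{thm:A}}
We apply Theorem \ref{thm:B} with $u=G_K$ and $\phi=0$. By Proposition \ref{prop:BT} (iii), the measure $\mu_K$ is carried by $Z=\{G_K=0\}$. By \eqref{eq:flat-formula}, it gives no mass to $F(G_K)$. It is therefore carried by the rectifiable Borel set
\[
Z\setminus F(G_K)=\Big\{x:G_K(x)=0,\ \limsup_{r\to0}\frac1r\sup_{B_r(x)}G_K>0\Big\},
\]
and all assertions of the theorem follow. \hfill\qed

\appendix

\section{Construction of the obstacles}\label{app:obstacles}

\begin{proof}[Proof of Lemma \ref{lem:obstacles}]
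\emph{Step 1. The profile.} Since $w$ is bounded and satisfies \eqref{eq:uniformly-flat}, there exist $A>0$ and radii $r_0>r_1>\dots$ tending to zero, with $r_0\geq\operatorname{diam}\TT$, such that $w\leq A2^{-\ell}d$ on $\{d\leq r_\ell\}$. For $s\geq0$, define
\[
m(s)=2A\sum_{\ell=0}^\infty2^{-\ell}\left(\frac s{s+r_{\ell+1}^2}\right)^{1/2},\qquad\Phi(s)=\sqrt s\,m(s).
\]
The function $m$ is bounded, continuous, and nondecreasing, and $m(0)=0$. For each $r>0$, the function
\[
q(s)=\frac{s}{\sqrt{s+r^2}}=\sqrt{s+r^2}-\frac{r^2}{\sqrt{s+r^2}}
\]
is concave and satisfies $q/2\leq sq'\leq q$. The series for $\Phi$ converges with all its derivatives locally uniformly in $(0,\infty)$. Hence $\Phi$ is smooth and increasing there, and
\begin{equation}\label{eq:profile}
\Phi''\leq0,\qquad\tfrac12\Phi(s)\leq s\Phi'(s)\leq\Phi(s).
\end{equation}
Where $r_{\ell+1}<d\leq r_\ell$, the $\ell$th term alone gives $\Phi(d^2)\geq\sqrt2A2^{-\ell}d\geq w$. Since $w=0$ on $E$, we have $w\leq\Phi(d^2)$ on all of $\TT$.

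\medskip
\noindent\emph{Step 2. Regularization of the distance.} Fix $\varepsilon$. Choose a finite subset of $E$ whose distance function $d_1$ satisfies $d^2\leq d_1^2\leq d^2+\varepsilon/2$, and let $Y\subset\CC^n$ be its periodic lift. For $0<\tau\leq\varepsilon$, define the smooth periodic function
\[
D(x)=\frac\varepsilon2-\tau\log\sum_{y\in Y}e^{-|x-y|^2/\tau}.
\]
Since $\tau<1$, we have
\[
1\leq\sum_{y\in Y}e^{-(|x-y|^2-d_1(x)^2)/\tau}\leq\sum_{y\in Y}e^{-(|x-y|^2-d_1(x)^2)}\leq C_Y,
\]
with $C_Y$ independent of $x$ and $\tau$. We fix $\tau$ so that $\tau\log C_Y<\varepsilon/2$, and set $D_\varepsilon=D$. Then $d^2<D\leq d^2+\varepsilon$.

Let $\langle\cdot\rangle$ denote the average over $y\in Y$ with weights proportional to $e^{-|x-y|^2/\tau}$, and let $\Sigma\geq0$ be the covariance matrix of $x-y$. Direct differentiation gives $\nabla D=2\langle x-y\rangle$ and $\nabla^2D=2I-4\Sigma/\tau$. In particular,
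\begin{equation}\label{eq:viscous-eikonal}
\Box D=n-\frac1\tau\Big(\big\langle|x-y|^2\big\rangle-|\partial D|^2\Big)\leq n.
\end{equation}
Since $\nabla^2D\leq2I$, Taylor's formula gives $0<D\big(x-\tfrac12\nabla D(x)\big)\leq D(x)-|\partial D(x)|^2$. Thus
\begin{equation}\label{eq:gradient-upper}
|\partial D|^2\leq D.
\end{equation}
Moreover, $\langle|x-y|^2\rangle\geq d^2\geq D-\varepsilon$. Hence \eqref{eq:viscous-eikonal} implies
\begin{equation}\label{eq:gradient-lower}
|\partial D|^2\geq D-(n+1)\varepsilon\quad\text{wherever }\Box D\geq0.
\end{equation}

\noindent\emph{Step 3. Verification.} Write $\psi=\psi_\varepsilon=\Phi(D)$. Property (i) follows from Step 1 and $D>d^2$. By \eqref{eq:profile} and \eqref{eq:gradient-upper}, we have $|\partial\psi|=\Phi'(D)|\partial D|\leq\Phi(D)/\sqrt D=m(D)$, which is (ii).

To prove (iii), note that $\Box\psi\leq\Phi'(D)\,\Box D$ by concavity. So \eqref{eq:obstacle-condition} holds wherever $\Box D<0$. At a point where $\Box D\geq0$, \eqref{eq:viscous-eikonal} gives $\psi\,\Box\psi\leq n\,\Phi(D)\Phi'(D)$. If $D\geq2(n+1)\varepsilon$ at this point, then $D\leq2|\partial D|^2$ by \eqref{eq:gradient-lower}, and \eqref{eq:profile} yields
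\[
\Phi(D)\Phi'(D)\leq2D\,\Phi'(D)^2\leq4|\partial\psi|^2.
\]
Otherwise, \eqref{eq:profile} yields
\[
\Phi(D)\Phi'(D)\leq m(D)^2\leq m\big(2(n+1)\varepsilon\big)^2,
\]
which is at most $\eta$ when $\varepsilon$ is small. In both cases, \eqref{eq:obstacle-condition} holds.
\end{proof}

\end{document}
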